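\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Id}{\mathrm{Id}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\title[Integer points on shrinking arcs]{Integer points on expanding dilates of shrinking arcs and a conjecture of Schmidt}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a nonplanar $C^{2n}$ curve in $\R^n$. We prove that only $O(\log^nN)$ integer points lie within distance $N^{-1}$ of an arc of length $N^{1-1/n}$ of the dilate $N\gamma$. Both exponents of $N$ are optimal. By the same method, a strictly convex graph with monotone third derivative has $O(N^{1/2}\log^4N)$ integer points in a square of side $N$. Schmidt (1985) conjectured the optimal exponent $1/2$ for graphs with monotone second derivative, and Bombieri and Pila (1989) reached it in the limit of infinitely many derivatives. Under Schmidt's own hypothesis we lower the exponent $3/5$ of Swinnerton-Dyer (1974) and Schmidt to $4/7$.
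\end{abstract}

\maketitle

\section{Introduction}

Given a real function $f$ on an interval, let $Z(f)$ denote the number of integer points on its graph. Following Jarn\'ik~\cite{Jarnik}, one asks how large $Z(f)$ can be if $f$ is strictly convex and its graph lies in a square of side $N$. Jarn\'ik showed that the maximum has order $N^{2/3}$. Swinnerton-Dyer~\cite{SD} found that smoothness lowers the exponent: the $N$-fold dilate of a fixed strictly convex $C^3$ curve carries $O(N^{3/5+\epsilon})$ integer points. Schmidt~\cite{Schmidt} proved this bound with a constant independent of the curve when $f''$ is monotone, for instance when $f'''$ does not vanish. He conjectured that the correct exponent is $1/2$. The parabola $y=x^2/N$ shows that it cannot be smaller.

Bombieri and Pila~\cite{BP} obtained the bound $O(N^{1/2+\epsilon})$ for the dilates of a fixed strictly convex $C^\infty$ curve. For functions with nonvanishing $D$-th derivative they obtained a uniform bound with an exponent $1/2+\epsilon_D$, where $\epsilon_D>0$ tends to $0$ as $D\to\infty$. This exponent drops below $3/5$ only when $D$ is in the hundreds. Pila~\cite{Pila} and Huxley~\cite{Huxley07} improved the estimates for finitely differentiable curves by assuming in addition that certain determinants of derivatives do not vanish. As far as we know, $3/5$ has remained the best exponent for three derivatives, and it has remained open whether any finite $D$ gives the exponent $1/2$. We show that $D=4$ does.

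\begin{theorem}\label{thm:uniform}
Let $f$ be a strictly convex or strictly concave function on an interval, whose graph lies in an axis-parallel square of side $N\geq2$.
\begin{enumerate}
\item[(a)] If $f'''$ exists and is monotone, then $Z(f)\ll N^{1/2}\log^4N$.
\item[(b)] If $f''$ exists and is monotone, then $Z(f)\ll N^{4/7}\log^3N$.
\end{enumerate}
Monotonicity is meant in the weak sense, and the implied constants are absolute.
\end{theorem}

If $f^{(D)}$ exists and does not vanish for some $D\geq4$, then by Rolle's theorem the graph splits into $O(D)$ arcs to which (a) applies. Hence $Z(f)\ll DN^{1/2}\log^4N$. Part (a) is the conclusion of Schmidt's conjecture with the hypothesis moved up by one derivative. We do not prove the conjecture under its original hypothesis, where our result is (b).

The proof is local. It bounds the number of points on each short arc separately, and it works in every dimension.

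\begin{definition}[Nonplanar curve]
Let $J$ be a compact interval. A $C^n$ curve $\gamma:J\to\R^n$ is \emph{nonplanar} if $\gamma^{(1)}(s),\ldots,\gamma^{(n)}(s)$ form a basis of $\R^n$ for every $s\in J$.
\end{definition}

\begin{theorem}\label{thm:arcs}
Let $n\geq2$ and let $\gamma:J\to\R^n$ be a nonplanar $C^{2n}$ curve. Let $N\geq2$, $x\in\R^n$ and $0\leq\epsilon\leq1$, and let $I\subset J$ be an interval of length at most $N^{-1/n-\epsilon}$. Then the number of points of $\Z^n$ within distance $N^{-1-\epsilon}$ of $x+N\gamma(I)$ is
\[
O_\gamma\bigl(\min(\epsilon^{-1},\log N)^n\bigr).
\]
In particular, $O_\gamma(N^{1/n}\log^nN)$ points of $\Z^n$ lie within distance $N^{-1}$ of $x+N\gamma(J)$.
\end{theorem}

For example, let $Q$ be any positive definite real binary quadratic form and let $x\in\R^2$. Covering a shell by boundedly many translates of a neighborhood of an ellipse, we get
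\[
\#\{m\in\Z^2:T\leq Q(m-x)\leq T+1\}\ll_Q T^{1/4}\log^2T\qquad(T\geq4).
\]
This bounds the number of Laplace eigenvalues of an arbitrary flat $2$-torus in a unit interval, with the exponent that the conjectured error term in the circle problem would give.

For plane curves we can also allow a thicker neighborhood, or one derivative fewer.

\begin{theorem}\label{thm:near}
Let $k\in\{3,4\}$, and let $f\in C^k([0,1])$ have nonvanishing second derivative. For $N\geq2$ and $0\leq\delta\leq1$, the number of $(x,y)\in\Z^2$ with $0\leq x\leq N$ and $\abs{y-Nf(x/N)}\leq\delta$ is
\[
O_f\bigl((N^{4/(k+4)}+\delta^{1/4}N^{3/4}+\delta N)\log^2N\bigr).
\]
\end{theorem}

For small $\delta$ this improves the extensions of Swinnerton-Dyer's method in \cite{HT,Trifonov}. For $\delta$ larger than about $N^{-0.48}$, exponential sums do better~\cite{Huxley03}. Integer points near space curves are studied by other methods in \cite{Huang,Near}.

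\subsubsection*{The method}
Lemma~\ref{lem:identity} resembles an identity of Shah and Yang~\cite[Lemma~2.1]{SY}. For a suitably nondegenerate curve $\Phi$ in $\mathrm{SL}(n+1,\R)$ and $a(t)=\mathrm{diag}(t^n,t^{-1},\ldots,t^{-1})$, they construct a nilpotent matrix $B_s$ from the derivatives of the curve so that all positive powers of $t$ cancel in
\[
a(t)\Phi(s+t^{-1})(\Id-tB_s).
\]
Thus a piece of size $t^{-1}$, expanded by $t^n$, is bounded up to a unipotent factor, and finitely many derivatives determine this factor. They then apply an equidistribution theorem for polynomial trajectories.

Our identity has the same two rates, with $t^n=N$, and a similar cancellation, but our nilpotent operator acts on polynomials of degree at most two. The unipotent factor then changes a polynomial only in its terms of lower degree, and such changes do not affect a Vandermonde determinant. As a result, an arc of length $N^{1-1/n}$ contains no more lattice points than a bounded box does, up to logarithms. This determinant estimate needs no equidistribution theorem.

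\subsubsection*{Earlier work on short arcs}
Cilleruelo and C\'ordoba~\cite{CC} proved that an arc of length $N^{1/2-\epsilon}$ on a circle of radius $N$ centered at the origin contains $O(1/\epsilon)$ integer points. Konyagin and Steger~\cite{KS} and Coppersmith~\cite{Coppersmith} bounded the number of roots of a monic polynomial congruence in a short interval. These results use the integrality of the defining equation. Theorem~\ref{thm:arcs} shows that a bound of the same kind holds with no equation at all.

The use of determinants of monomials to count points on curves is due to Bombieri and Pila~\cite{BP}. Estimating such determinants through approximation by polynomials of lower degree goes back to Fekete~\cite{Fekete}, and in several variables to Zaharjuta~\cite{Zaharjuta}. The use of high powers of a small polynomial is as in \cite{Coppersmith}.

Stehl\'e, Lef\`evre and Zimmermann~\cite{SLZ,Stehle} adapted Coppersmith's method to the search for integer points near smooth graphs. Both $N^{4/7+\epsilon}$ and $N^{1/2+\epsilon}$ occur in their work as running times, that is, as numbers of intervals on which auxiliary polynomials can be constructed. Those algorithms rely on the heuristic that the auxiliary polynomials have no common factor, so they do not prove a bound on the number of points. In Proposition~\ref{prop:count} we make every leading form small, and the question of common factors does not arise.

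\subsubsection*{Notation}
We write $A\ll B$ or $A=O(B)$ if $\abs{A}\leq CB$ for a constant $C$, and $A\asymp B$ if $A\ll B\ll A$. When such a relation is a hypothesis, the constants in the conclusion may depend on its constant. The Euclidean norm and the length of an interval are both written $\abs{\cdot}$. For a polynomial $F$, let $\norm{F}$ be the sum of the absolute values of its coefficients, so that $\norm{FG}\leq\norm{F}\norm{G}$. Let $\cP_e$ be the space of real polynomials of degree at most $e$ in $z=(z_1,\ldots,z_n)$.

\subsubsection*{Plan of the article}
The identity is proved in \S\ref{sec:identity} and the determinant estimate in \S\ref{sec:count}. In \S\ref{sec:arcs} we combine them to prove Theorem~\ref{thm:arcs} and a version for thicker plane arcs. In \S\ref{sec:convex} we sum the latter along a convex graph to obtain Theorems~\ref{thm:near} and~\ref{thm:uniform}. We end with an example showing that the exponents in Theorem~\ref{thm:arcs} and Theorem~\ref{thm:uniform}(a) are optimal.

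\section{Basic identity}\label{sec:identity}

\begin{definition}
Let $n\geq2$ and $K\geq1$. A \emph{$K$-system} is a tuple of quadratic forms
\[
q_i(z)=z_i^2-z_n\ell_i(z)\qquad(1\leq i<n),
\]
where the $\ell_i$ are linear forms with $\norm{\ell_i}\leq K$. A \emph{lowering operator} is a linear map $B:\cP_2\to\cP_2$ which sends quadratic forms to linear forms and vanishes on $\cP_1$.
\end{definition}

A lowering operator satisfies $B^2=0$, so $r\mapsto\Id-rB$ is a unipotent one-parameter group.

Let $\gamma$ be as in Theorem~\ref{thm:arcs}. For $s\in J$, let $g_s$ be the inverse of the matrix with columns $\gamma^{(j)}(s)/j!$, $1\leq j\leq n$, and put
\[
\phi_s(h)=g_s\bigl(\gamma(s+h)-\gamma(s)\bigr).
\]
Since $J$ is compact, $g_s$ and $g_s^{-1}$ are bounded.

\begin{lemma}[Basic identity]\label{lem:identity}
There is $K\geq1$, depending only on $\gamma$, with the following property. For every $s\in J$ there are a $K$-system $(q_i)$ and a lowering operator $B_s$ with $\norm{B_sq_i}\leq K$ such that, whenever $t>0$ and $s+\eta t^{-1}\in J$, the point $z=t^n\phi_s(\eta t^{-1})$ satisfies
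\begin{equation}\label{eq:identity}
z_n=O_\gamma(\abs{\eta}^n),\qquad
\bigl((\Id-t^nB_s)q_i\bigr)(z)=O_\gamma(\eta^{2n})\quad(1\leq i<n).
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi_s=(\varphi_1,\ldots,\varphi_n)$. By Taylor's formula, $\varphi_j(h)=h^j+O(\abs{h}^{n+1})$. This gives the first estimate. It also shows that the Taylor expansions of the $2n-1$ functions
\[
\varphi_1,\ \ldots,\ \varphi_n,\ \varphi_1\varphi_n,\ \ldots,\ \varphi_{n-1}\varphi_n
\]
begin with $h,h^2,\ldots,h^{2n-1}$ respectively. Their Taylor polynomials of order $2n-1$ therefore form a basis of the polynomials of degree less than $2n$ without constant term. The matrix of this basis is unitriangular with bounded entries, and hence so is its inverse.

Expand the Taylor polynomial of $\varphi_i^2$ in this basis. We obtain linear forms $\ell_i$ and $b_i$, with coefficients bounded uniformly in $s$, such that the function
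\[
\varphi_i^2-\varphi_n\,\ell_i(\phi_s)-b_i(\phi_s)
\]
and its first $2n-1$ derivatives vanish at $0$. Its $2n$-th derivative is bounded, so the function is $O(h^{2n})$.

Put $q_i=z_i^2-z_n\ell_i$. These forms are linearly independent, so there is a lowering operator with $B_sq_i=b_i$ for all $i$. By homogeneity,
\[
\bigl((\Id-t^nB_s)q_i\bigr)\bigl(t^n\phi_s(h)\bigr)=t^{2n}(q_i-b_i)(\phi_s(h))=O\bigl((th)^{2n}\bigr).
\]
Now take $h=\eta t^{-1}$.
\end{proof}

For $n=2$ we also need the identity with an explicit remainder. A shear removes the cubic term of the curve, and after it we can take $\ell_1=0$.

\begin{lemma}\label{lem:plane}
Let $\Lambda,L>0$ and $W=L^2/\Lambda$. Let $\tau\in\R$ and $E\geq0$ satisfy $\abs{\tau}L\ll\Lambda$ and $E\ll W$. Suppose that
\begin{equation}\label{eq:strip}
\abs{h}\leq L,\qquad\Bigl\lvert w-\frac{h^2}{\Lambda}-\frac{2\tau h^3}{\Lambda^2}\Bigr\rvert\leq E,
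\end{equation}
and put $u=h+\tau w$. Then
\[
w\ll W,\qquad u\ll L,\qquad u^2-\Lambda w\ll\Lambda E+\tau^2W^2.
\]
\end{lemma}

\begin{proof}
The first two estimates follow from the hypotheses on $\tau$ and $E$. Write $w=h^2/\Lambda+2\tau h^3/\Lambda^2+r$ with $\abs{r}\leq E$. Then
\[
u^2-\Lambda w=\tau^2w^2+\frac{4\tau^2h^4}{\Lambda^2}+(2\tau h-\Lambda)r,
\]
which gives the third.
\end{proof}

\section{Lattice points in unipotently deformed boxes}\label{sec:count}

Fix a $K$-system $(q_i)$, a lowering operator $B$ and a number $R\geq2$. Let $\Omega$ be the set of $z\in[-R,R]^n$ such that
\begin{equation}\label{eq:Omega}
\abs{z_n}\leq K,\qquad\bigl\lvert\bigl((\Id-B)q_i\bigr)(z)\bigr\rvert\leq K\quad(1\leq i<n).
\end{equation}
For $B=0$ this set lies in a box whose size depends only on $K$. For large $B$ it can be long and thin. All constants in this section depend only on $n$ and $K$. In particular they do not depend on $B$.

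\begin{proposition}\label{prop:count}
Let $\Delta$ be a lattice in $\R^n$, let $p\in\R^n$, and put $S=(p+\Delta)\cap\Omega$.
\begin{enumerate}
\item[(i)] There is a constant $\lambda_0\geq3$ such that, if every nonzero vector of $\Delta$ has length at least $\lambda\geq\lambda_0$, then
\[
\#S\ll\Bigl(1+\frac{\log R}{\log\lambda}\Bigr)^n.
\]
\item[(ii)] For every $\Delta$ we have $\#S\ll\#(\Delta\cap[-1,1]^n)\,\log^nR$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that, up to terms of lower degree, a form of degree $e$ is much smaller on $\Omega$ than the trivial bound $R^e$. Put $C_1=2K^2$.

\medskip
\noindent\emph{Claim. For every form $F$ of degree $e$ there is a polynomial $G$ of degree less than $e$ such that $\abs{F-G}\leq C_1^eR^n\norm{F}$ on $\Omega$.}

\medskip
We argue by induction on $e$. By linearity we may assume that $F$ is a monomial. If $e<n$, take $G=0$. If $e\geq n$, then $F$ is divisible by $z_n$ or by some $z_i^2$ with $i<n$.

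Suppose that $F=z_nF_1$, and let $G_1$ correspond to $F_1$ by the induction hypothesis. Then $\abs{F-z_nG_1}\leq KC_1^{e-1}R^n$ on $\Omega$, which suffices.

Suppose that $F=z_i^2F_2$, so that $F=q_iF_2+z_n\ell_iF_2$. Let $G_2$ and $G_1$ correspond to the forms $F_2$ and $\ell_iF_2$, of degrees $e-2$ and $e-1$. Since $Bq_i$ is linear, the polynomial
\[
\bigl((\Id-B)q_i\bigr)\,(F_2-G_2)+z_n(\ell_iF_2-G_1)
\]
differs from $F$ by terms of degree less than $e$. By \eqref{eq:Omega}, its absolute value on $\Omega$ is at most $(KC_1^{e-2}+K^2C_1^{e-1})R^n\leq C_1^eR^n$. This proves the claim.

\medskip
By reduction theory~\cite{Cassels}, $\Delta$ has a basis $v_1,\ldots,v_n$ with $\prod_j\abs{v_j}\ll\det\Delta$. Let $v_1^*,\ldots,v_n^*$ be the dual linear forms. Cramer's rule and Hadamard's inequality give a constant $C_2$ with
\begin{equation}\label{eq:dual}
\norm{v_j^*}\leq C_2/\abs{v_j}.
\end{equation}
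Put $\lambda_0=\max(3,(C_1C_2)^2)$.

(i) Let $M=\#S$, and assume that $M\geq1$. The affine functions $y_j(z)=v_j^*(z-p)$ take integer values on $S$, and the monomials $y^\alpha$ of degree at most $e$ span $\cP_e$. Every function on the finite set $S$ is the restriction of a polynomial. Going through the monomials in order of degree, we can therefore select $y^{\alpha_1},\ldots,y^{\alpha_M}$ such that, for each $e$, those of degree at most $e$ restrict to a basis of $\cP_e|_S$. Then
\[
D=\det\bigl(y^{\alpha_j}(z)\bigr)_{z\in S,\ 1\leq j\leq M}
\]
is a nonzero integer.

Let $e_j$ be the degree of $y^{\alpha_j}$. By \eqref{eq:dual}, the leading form of $y^{\alpha_j}$, as a polynomial in $z$, has norm at most $(C_2/\lambda)^{e_j}$. By the claim there is a polynomial $G_j$ of degree less than $e_j$ with
\[
\abs{y^{\alpha_j}-G_j}\leq(C_1C_2/\lambda)^{e_j}R^n\leq\lambda^{-e_j/2}R^n\quad\text{on }S.
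\]
On $S$, the polynomial $G_j$ agrees with a real linear combination of the selected monomials of degree less than $e_j$. So replacing every column $y^{\alpha_j}$ by $y^{\alpha_j}-G_j$ multiplies the matrix by a unitriangular one and leaves $D$ unchanged. By Hadamard's inequality,
\begin{equation}\label{eq:Hadamard}
1\leq\abs{D}\leq M^{M/2}R^{nM}\lambda^{-(e_1+\cdots+e_M)/2}.
\end{equation}

Let $e=\lfloor(M/2)^{1/n}\rfloor$. There are at most $e^n\leq M/2$ monomials of degree less than $e$, so $e_1+\cdots+e_M\geq Me/2$. Hence \eqref{eq:Hadamard} gives
\[
e\log\lambda\leq2\log M+4n\log R.
\]
Since $\log\lambda\geq1$ and $M<2(e+1)^n$, we get
\[
e\leq2\log2+2n\log(e+1)+4n\frac{\log R}{\log\lambda}.
\]
Therefore $e\ll1+\log R/\log\lambda$, and (i) follows.

(ii) Put $r_j=\lceil C_2\lambda_0/\abs{v_j}\rceil$, and let $\Delta'$ be the lattice generated by the vectors $r_jv_j$. If $0\neq v\in\Delta'$, then $\abs{v_j^*(v)}\geq r_j$ for some $j$, so $\abs{v}\geq\lambda_0$ by \eqref{eq:dual}. Applying (i) to each coset of $\Delta'$ in $p+\Delta$, we obtain
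\[
\#S\ll r_1\cdots r_n\log^nR\ll\prod_j\max(1,\abs{v_j}^{-1})\cdot\log^nR.
\]
The vectors $\sum_jk_jv_j$ with integers $0\leq k_j\leq1/(n\abs{v_j})$ all lie in $[-1,1]^n$. So the last product is $O(\#(\Delta\cap[-1,1]^n))$.
\end{proof}

\section{Expanding dilates of shrinking arcs}\label{sec:arcs}

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
Constants may depend on $\gamma$. Fix $s\in I$ and put $t=N^{1/n}$. Every point of $I$ has the form $s+\eta t^{-1}$ with $\abs{\eta}\leq N^{-\epsilon}$. So if $v\in\Z^n$ is one of the points to be counted, then for some such $\eta$,
\[
z':=g_s\bigl(v-x-N\gamma(s)\bigr)=t^n\phi_s(\eta t^{-1})+O(N^{-1-\epsilon}).
\]
Both $z'$ and $t^n\phi_s(\eta t^{-1})$ lie in a ball of radius $O(N)$ about the origin. On this ball the gradient of $(\Id-NB_s)q_i$ is $O(N)$. Hence \eqref{eq:identity} gives
\[
z_n'\ll N^{-\epsilon},\qquad\bigl((\Id-NB_s)q_i\bigr)(z')\ll N^{-\epsilon}.
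\]

Put $\mu=N^{\epsilon/2}$, $z=\mu z'$ and $B=\mu NB_s$. By homogeneity,
\[
\bigl((\Id-B)q_i\bigr)(z)=\mu^2\bigl((\Id-NB_s)q_i\bigr)(z')\ll1.
\]
Also $z_n\ll1$ and $\abs{z}\ll N^2$. After enlarging $K$, we see that $z$ belongs to the set $\Omega$ of \S\ref{sec:count} with $R\ll N^2$. As $v$ varies, the points $z$ are distinct and lie in one translate of the lattice $\Delta=\mu g_s\Z^n$. The nonzero vectors of $\Delta$ have length at least $c\mu$, where $c>0$ depends only on $\gamma$.

Thus $\#(\Delta\cap[-1,1]^n)\ll1$, and Proposition~\ref{prop:count}(ii) gives the bound $O(\log^nN)$. If $c\mu\geq\max(\lambda_0,\mu^{1/2})$ and $\epsilon>0$, then Proposition~\ref{prop:count}(i) gives the bound $O(\epsilon^{-n})$. In the remaining case $\mu\ll1$, so $\log N\ll\epsilon^{-1}$ and the first bound suffices.

For the last assertion, take $\epsilon=0$ and cover $J$ by $O(N^{1/n})$ intervals of length at most $N^{-1/n}$.
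\end{proof}

With fewer derivatives, or a thicker neighborhood, the lattice attached to an arc may have short vectors. In the plane we measure this by
\[
\nu(\beta;U,W)=\#\{(x,y)\in\Z^2:\abs{x}\leq U,\ \abs{y-\beta x}\leq W\}.
\]
For $C\geq1$ we have
\begin{equation}\label{eq:doubling}
\nu(\beta;CU,CW)\ll C^2\,\nu(\beta;U,W).
\end{equation}
Indeed, the larger parallelogram is covered by $O(C^2)$ translates of the smaller one scaled by $1/2$. The differences of the integer points in one such translate lie in the smaller parallelogram.

\begin{corollary}\label{cor:window}
Let $\Lambda,L,W,\tau,E$ be as in Lemma~\ref{lem:plane}, and let $U>0$ satisfy
\[
\Lambda E+\tau^2W^2\ll U^2.
\]
Then for all $x_0,y_0,\beta\in\R$, the number of integer points $(x_0+h,\,y_0+\beta h+w)$ with $(h,w)$ satisfying \eqref{eq:strip} is
\[
O\bigl(\nu(\beta;U,W)\log^2(2+L/U)\bigr).
\]
\end{corollary}

\begin{proof}
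Use the affine coordinates $z=(u/U,\,w/W)$, where $u=h+\tau w$. Let $q_1=z_1^2$, and let $B$ be a lowering operator with $Bq_1=\Lambda WU^{-2}z_2$. By Lemma~\ref{lem:plane}, the points to be counted lie in $\Omega$, with $K\ll1$ and $R\ll2+L/U$. In these coordinates $\Z^2$ becomes a translate of
\[
\Delta=\Bigl\{\Bigl(\frac{x+\tau(y-\beta x)}{U},\ \frac{y-\beta x}{W}\Bigr):(x,y)\in\Z^2\Bigr\}.
\]
A point of $\Delta\cap[-1,1]^2$ has $\abs{y-\beta x}\leq W$ and $\abs{x}\leq U+\abs{\tau}W\ll U$. Now apply Proposition~\ref{prop:count}(ii) and \eqref{eq:doubling}.
\end{proof}

We will apply the corollary to the graph of a function $F$ with $F''>0$ over an interval with left endpoint $x_0$. We then take
\begin{equation}\label{eq:Taylor}
y_0=F(x_0),\quad\beta=F'(x_0),\quad\Lambda=\frac{2}{F''(x_0)},\quad
\tau=0\ \text{ or }\ \tau=\frac{\Lambda^2F'''(x_0)}{12}.
\end{equation}
Points on the graph satisfy \eqref{eq:strip} as soon as $E$ bounds the remainder of the Taylor polynomial of $F$. This polynomial has degree two for the first choice of $\tau$ and degree three for the second.

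\section{Integer points on convex graphs}\label{sec:convex}

The quantity $\nu$ is large only when the slope $\beta$ is close to a rational number with small denominator. Along a curved graph this happens rarely.

\begin{lemma}\label{lem:average}
Let $F''\asymp1/\Lambda_0$ on an interval $J$. Let $I_1,\ldots,I_m\subset J$ be intervals with disjoint interiors, left endpoints $x_j$ and lengths $0<L_j\leq L$, where $L^2\ll\Lambda_0$. Then for $0<\theta\leq1$,
\[
\sum_{j=1}^m\nu\bigl(F'(x_j);\,\theta L_j,\,L_j^2/\Lambda_0\bigr)\ll m+L\log(2+\theta L)+\frac{\theta L^2\abs{J}}{\Lambda_0}.
\]
\end{lemma}

\begin{proof}
The vectors $(x,y)$ with $x=0$ contribute $O(m)$. By symmetry it remains to consider $1\leq x\leq\theta L$. If $(x,y)$ is counted for some $j$, then $y$ lies within $O(1)$ of the interval $xF'(J)$. So for each $x$ there are $O(1+x\abs{J}/\Lambda_0)$ possible values of $y$.

Fix $(x,y)$ and a number $l\leq L$ which is a power of $2$. Consider the indices $j$ with $l\leq L_j<2l$ for which $(x,y)$ is counted. If there is one, then $x\leq2l$. Each of them satisfies
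\[
\abs{F'(x_j)-y/x}\leq\frac{4l^2}{\Lambda_0x},
\]
so the corresponding points $x_j$ lie in an interval of length $O(l^2/x)$. These points are at least $l$ apart, so their number is $O(1+l/x)=O(l/x)$. Summing over $l$, we find that $(x,y)$ is counted $O(L/x)$ times. Finally,
\[
\sum_{1\leq x\leq\theta L}\Bigl(1+\frac{x\abs{J}}{\Lambda_0}\Bigr)\frac{L}{x}\ll L\log(2+\theta L)+\frac{\theta L^2\abs{J}}{\Lambda_0}.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:near}}
We may assume that $f''>0$. We prove the bound for all the functions $F(x)=Nf(x/N)+c$, uniformly in $c\in\R$. Put
\[
\delta_0=N^{(4-3k)/(k+4)}.
\]
Then $N^{-1}\leq\delta_0\leq N^{-1/3}$ and $\delta_0^{1/4}N^{3/4}=N^{4/(k+4)}$. It suffices to prove the bound $O(\delta^{1/4}N^{3/4}\log^2N)$ for $\delta_0\leq\delta\leq N^{-1/3}$. Indeed, a smaller $\delta$ may be replaced by $\delta_0$. For a larger $\delta$, the region is covered by $O(\delta N^{1/3})$ vertical translates of the region for $N^{-1/3}$, each of which then contains $O(N^{2/3}\log^2N)$ integer points.

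Put $U=(N\delta)^{1/2}$, so that $1\leq U\leq N^{1/3}$. Divide $[0,N]$ into intervals of equal length $L$, where
\[
(N/U)^{1/2}\leq L\leq2(N/U)^{1/2}.
\]
Then $U\leq L\ll N^{k/(k+4)}$. On each interval use \eqref{eq:Taylor}, with the first choice of $\tau$ if $k=3$ and the second if $k=4$. We have $\Lambda\asymp N$, $\tau\ll1$ and $W\asymp1/U$. The Taylor remainder is $O(L^k/N^{k-1})=O(\delta_0)$, so we may take $E\ll\delta$. Since $\delta=U^2/N\leq1/U$, we get
\[
\abs{\tau}L\ll\Lambda,\qquad E\ll W,\qquad\Lambda E+\tau^2W^2\ll U^2.
\]
So Corollary~\ref{cor:window} applies. We sum over the intervals using \eqref{eq:doubling} and Lemma~\ref{lem:average}, with $\Lambda_0=N$ and $\theta=U/L$. The number of points is
\[
\ll\bigl(N/L+L\log(2+U)+LU\bigr)\log^2N\ll(NU)^{1/2}\log^2N,
\]
and $(NU)^{1/2}=\delta^{1/4}N^{3/4}$.\qed

\subsection*{Proof of Theorem~\ref{thm:uniform}}
Replacing $f$ by $-f$ if necessary, we assume that $f$ is strictly convex. In case (a), $f'''$ changes sign at most once. After cutting the interval in two, we may assume that it does not change sign. Then in both cases $f''$ is nonnegative and monotone. A monotone derivative is continuous by Darboux's theorem. So $f''$ is continuous, and in case (a) so is $f'''$.

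\subsubsection*{Reduction to arcs on which $f''$ is almost constant}
Three integer points of the graph, with abscissae $x_1<x_2<x_3$, span a nondegenerate lattice triangle. Twice its area equals
\[
\tfrac12f''(\zeta)(x_2-x_1)(x_3-x_2)(x_3-x_1)
\]
for some $\zeta\in(x_1,x_3)$, and is at least $1$. So the interval on which $f''<N^{-3}$ carries at most two integer points.

If $f''\geq1/\Lambda_0$ on $[a,b]$, then
\begin{equation}\label{eq:height}
\frac{(b-a)^2}{4\Lambda_0}\leq f(a)+f(b)-2f\Bigl(\frac{a+b}{2}\Bigr)\leq2N.
\end{equation}
So the interval on which $f''>N$ has length at most $3$. The rest of the domain is a union of $O(\log N)$ intervals, on each of which
\[
1/\Lambda_0\leq f''\leq2/\Lambda_0
\]
for some $\Lambda_0>0$. Fix one of them. We may shrink it to an interval $J=[a,b]$ with integer endpoints, and assume that $a<b$. Then $\abs{J}\leq N$, and $\abs{J}^2\leq8N\Lambda_0$ by \eqref{eq:height}. At every point of $J$, the number $\Lambda$ in \eqref{eq:Taylor} lies in $[\Lambda_0,2\Lambda_0]$.

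\subsubsection*{Proof of \textup{(b)}}
Put $\rho=N^{-4/7}$ and $L=\rho\abs{J}$. Since $f''$ is continuous and monotone, we can divide $J$ into $O(1/\rho)$ intervals of lengths $L_j\leq L$, on each of which $f''$ varies by at most $\rho/\Lambda_0$. On the $j$-th interval, Corollary~\ref{cor:window} applies with
\[
\tau=0,\qquad E=\rho L_j^2/\Lambda_0,\qquad U=\rho^{1/2}L_j.
\]
We have $L^2\leq8\rho^2N\Lambda_0\leq8\Lambda_0$. So by \eqref{eq:doubling} and Lemma~\ref{lem:average} with $\theta=\rho^{1/2}$, the number of integer points over $J$ is
\[
\ll\Bigl(\frac1\rho+\rho N\log N+\frac{\rho^{5/2}\abs{J}^3}{\Lambda_0}\Bigr)\log^2N.
\]
Here $\abs{J}^3/\Lambda_0\leq8N^2$ and $\rho^{5/2}N^2=N^{4/7}$. So this is $O(N^{4/7}\log^2N)$. Summing over the $O(\log N)$ intervals $J$ proves (b).

\subsubsection*{Proof of \textup{(a)}}
Intersect the left half of $J$ with the intervals $[a+2^i,a+2^{i+1}]$, and the right half with the intervals $[b-2^{i+1},b-2^i]$, for $i\geq0$. This covers all but $O(1)$ of the integers of $J$ by $O(\log N)$ intervals $J'$ of positive length, each at distance at least $\abs{J'}$ from both $a$ and $b$.

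Fix such a $J'$ and put $X=\abs{J'}$. Let $x\in J'$. Since $f'''$ is monotone and does not change sign, $\abs{f'''}\geq\abs{f'''(x)}$ on one of the intervals $[x-X,x]$ and $[x,x+X]$. Both lie in $J$, where $f''$ varies by at most $1/\Lambda_0$. Therefore
\[
\abs{f'''}\leq\frac{1}{\Lambda_0X}\quad\text{on }J'.
\]

Put $\rho=N^{-1/2}$ and $L=\rho X$. Since $f'''$ is continuous and monotone, we can divide $J'$ into $O(1/\rho)$ intervals of length at most $L$, on each of which $f'''$ varies by at most $\rho/(\Lambda_0X)$. On each of them use \eqref{eq:Taylor} with the second choice of $\tau$. Then $\abs{\tau}\ll\Lambda_0/X$, and we may take
\[
E=\frac{\rho L^3}{\Lambda_0X}=\frac{\rho^2L^2}{\Lambda_0}.
\]
Hence $\abs{\tau}L\ll\Lambda$, $E\ll W$ and $\Lambda E+\tau^2W^2\ll\rho^2L^2$. So Corollary~\ref{cor:window} applies with $U=\rho L$. Moreover,
\[
U=\rho^2X\leq1,\qquad W\leq\rho^2X^2/\Lambda_0\leq8,
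\]
so $\nu(\beta;U,W)\ll1$ for every $\beta$. Each of the $O(N^{1/2})$ intervals therefore carries $O(\log^2N)$ integer points. Summing over the $O(\log^2N)$ choices of $J$ and $J'$ proves (a).\qed

\medskip
We conclude by showing that the exponents in Theorem~\ref{thm:arcs} and Theorem~\ref{thm:uniform}(a) cannot be improved.

\begin{proposition}
Let $\gamma(s)=(s,s^2,\ldots,s^n)$ on $[0,1]$, and let $N=m^n$ for an integer $m\geq2$.
\begin{enumerate}
\item[(i)] For every interval $I\subset[0,1]$, the arc $N\gamma(I)$ contains at least $\abs{I}N^{1/n}-1$ integer points.
\item[(ii)] For $0<\epsilon\leq1/2$, at least $N^\epsilon$ integer points lie within distance $nN^{-1+2\epsilon}$ of $N\gamma([0,N^{-1/n}])$.
\end{enumerate}
\end{proposition}

\begin{proof}
For every integer $j$, the point $N\gamma(j/m)=(jm^{n-1},j^2m^{n-2},\ldots,j^n)$ is integral. This gives (i). For $0\leq j\leq N^\epsilon$, the point $N\gamma(j/N)=(j,j^2/N,\ldots,j^n/N^{n-1})$ lies within $nj^2/N$ of $(j,0,\ldots,0)$. This gives (ii).
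\end{proof}

For $n=2$ the dilated curve is the graph of $x^2/N$ on $[0,N]$, which satisfies the hypothesis of Theorem~\ref{thm:uniform}(a).

\end{document}
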